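\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}

\title[The SOS approximation of the Ising interface]{On the SOS approximation of the three-dimensional Ising interface across the roughening transition}
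\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the SOS approximation of the Dobrushin interface holds uniformly in the volume, on both sides of the roughening transition and through it. Consider the Ising model on $\Z^3$ in which a broken horizontal bond costs $\beta$ and a broken vertical bond costs a large constant $\gamma$. Then the characteristic function of the interface lies between those of the SOS models at inverse temperatures $\beta\pm e^{-\gamma/200}$. A similar bound holds for the free energy of a step, or of any other boundary profile. This locates the roughening transition of the Ising model up to an exponentially small error. We also show that the SOS model has a Gibbs measure, with no invariance assumed, only if it is localized under zero boundary conditions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\La=\La_L=[-L,L]^2\cap\Z^2$, and let $\cB$ be the set of bonds with at least one endpoint in $\La$. A boundary condition is a function $\xi:\Z^2\to\Z$ that vanishes on $\La$. The $(2+1)$-dimensional SOS model gives to each $\eta:\Z^2\to\Z$ with $\eta=\xi$ outside $\La$ the probability
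\[
\bbP^\xi_\beta(\eta)=\frac1{Z^\xi_\beta}\exp\Big(-\beta\sum_{xy\in\cB}|\eta(x)-\eta(y)|\Big).
\]
We omit $\xi$ when $\xi=0$. The model has a roughening point $\beta_R\in(0,\infty)$. Namely, as $L\to\infty$,
\begin{equation}\label{dich}
\Var_\beta(\eta(0))\ge c\log L\ \text{ if }\beta\le\beta_R,\qquad
\Var_\beta(\eta(0))=O(1)\ \text{ if }\beta>\beta_R,
\end{equation}
where $c>0$ is universal. The two phases were found in \cite{BW,FS}. The dichotomy \eqref{dich} is due to Lammers \cite{Lam}, combined with monotonicity in $\beta$; see \cite{AHPS,EL} or Lemma \ref{lem:mono}.

The SOS model is meant to describe the interface of the Ising model. Let $V=\La\times\{-M+1,\dots,M\}$, and consider spin configurations $\sigma:\Z^2\times\Z\to\{\pm1\}$ such that, outside $V$, $\sigma(x,z)=+1$ iff $z\le\xi(x)$. A bond that meets $V$ and joins opposite spins has weight $e^{-\beta}$ if it is horizontal and $e^{-\gamma}$ if it is vertical. Call $\cZ^\xi_M$ the partition function, and set
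\[
\cR(\xi)=\lim_{M\to\infty}\cZ^\xi_M/\cZ^0_M .
\]
Let $\mu_L$ be the limit as $M\to\infty$ of the Gibbs measure with the Dobrushin boundary condition $\xi=0$, and let $\mu^\pm$ be the plus and minus states on $\Z^3$.

\begin{definition}\label{def:h}
Consider the closed unit plaquettes that separate opposite spins. Their union has one unbounded connected component $\Gamma$, the \emph{interface}. The other components are called \emph{bubbles}. If $\sigma^\Gamma$ is the configuration with interface $\Gamma$ and no bubbles, the \emph{height} of the interface at $x$ is
\[
h(x)=\sum_{z\in\Z}\big(\one_{\{\sigma^\Gamma(x,z)=+1\}}-\one_{\{z\le0\}}\big).
\]
\end{definition}

For fixed $L$, the field $h$ converges to the SOS model as $\gamma\to\infty$. This says nothing about the behavior as $L\to\infty$ at a fixed $\gamma$, where bubbles and overhangs have positive density. Our main result is a comparison that is uniform in $L$. Let $J(\xi)$ be the sum of $|\xi(x)-\xi(y)|$ over the bonds $xy$ of the ring $\La_{L+1}\setminus\La_L$.

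\begin{theorem}\label{th:main}
There exists $\gamma_0$ such that the following holds for all $\gamma\ge\gamma_0$, with $\eps=e^{-\gamma/200}$, for all $\beta>\eps$ and all $L$. For every $f\in\R^\La$,
\begin{equation}\label{main1}
\bbE_{\beta-\eps}\big[e^{if\cdot\eta}\big]\ \le\ \mu_L\big[e^{if\cdot h}\big]\ \le\ \bbE_{\beta+\eps}\big[e^{if\cdot\eta}\big],
\end{equation}
and for every boundary condition $\xi$,
\begin{equation}\label{main2}
e^{-\eps J(\xi)}\,\frac{Z^\xi_{\beta+\eps}}{Z_{\beta+\eps}}\ \le\ \cR(\xi)\ \le\ e^{\eps J(\xi)}\,\frac{Z^\xi_{\beta-\eps}}{Z_{\beta-\eps}}.
\end{equation}
\end{theorem}

The three terms in \eqref{main1} are real and nonnegative. Expanding at $f=0$, one sees that the covariance matrix of $h$ lies between two SOS covariance matrices. A single step in the boundary condition has $J=2$, and a tilted plane has $J=O(L)$. Thus \eqref{main2} gives the same comparison for the step free energy, and for the excess surface tension at every tilt. In particular, the SOS model computes the roughening point of the Ising model.

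\begin{corollary}\label{cor:rough}
In the setting of Theorem \ref{th:main} one has $\mu^+\ne\mu^-$. Moreover:
\begin{enumerate}[(a)]
\item If $\beta\le\beta_R-\eps$, then the variance of $h(0)$ is of order $\log L$, and $\mu_L\to\frac12(\mu^++\mu^-)$ as $L\to\infty$.
\item If $\beta>\beta_R+\eps$, then the variance of $h(0)$ is bounded, and no limit point of $\mu_L$ is translation invariant.
\end{enumerate}
\end{corollary}

One of our tools also decides when the SOS model has a Gibbs measure.

\begin{theorem}\label{th:sos}
For all $\beta,L,\xi$ and $f$ one has $|\bbE^\xi_\beta[e^{if\cdot\eta}]|\le\bbE_\beta[e^{if\cdot\eta}]$. If $\beta\le\beta_R$ and $L$ is large, then for all $\xi$,
\[
\Var^\xi_\beta(\eta(0))\ge c\log L,\qquad \sup_k\bbP^\xi_\beta(\eta(0)=k)\le C/\sqrt{\log L},
\]
with $c,C$ universal. The SOS model on $\Z^2$ has a Gibbs measure if and only if $\beta>\beta_R$.
\end{theorem}

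Here is the idea behind Theorem \ref{th:main}. After the bubbles are summed out, the interface is an SOS surface decorated by a dilute gas of polymers. There are two obstacles to treating this as a perturbation. First, no expansion around the SOS model is available near $\beta_R$, and the model is massless for all $\beta\le\beta_R$. Second, the perturbation is not uniformly small, because overhangs are likely along a tall cliff.

Both are removed by a Fourier transform in the gradients. The transform of $e^{-\beta|t|}$ is bounded away from zero, so in the dual variables the polymers are uniformly small, cliffs included. We use this only to show that certain functions are positive and insensitive to local changes. Correlation inequalities do the rest, at all scales at once. For the lower bound in \eqref{main1} we write the interface as a hotter SOS model times a positive definite weight. For the upper bound we write it as an SOS model whose gradients are prescribed on a sparse random set of bonds. A monotonicity argument (Lemma \ref{lem:mono}) then trades that set for a small increase of $\beta$.

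\subsection{Discussion}
Dobrushin \cite{Dob} proved that the flat Ising interface is rigid at low temperature, and van Beijeren \cite{vB} proved it for $\beta>\log(1+\sqrt2)$, whatever the value of $\gamma$. The roughening transition was predicted in \cite{WGL}; see \cite{BFL} for its relation with the SOS limit and \cite{OS} for a recent account of the problem. Laslier and Lubetzky \cite{LL} have obtained a Gaussian limit for tilted interfaces at low temperature, and Jiang and Lang \cite{JL} have excluded roughening in dimension four and higher.

Our starting point is the work of Caputo, Martinelli and Toninelli \cite{CMT}. They show that at low temperature the cost of keeping the SOS surface above a wall is governed by the step free energy, by comparing partition functions with staircase boundary conditions. The estimate \eqref{main2} shows that these partition functions approximate their Ising counterparts, and that no low temperature assumption on $\beta$ is needed for this.

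As for Theorem \ref{th:sos}, Lammers and Ott \cite{LO} excluded Gibbs measures with translation invariant gradient for $\beta\le\frac18\log2$. Ott and Schweiger \cite{OS} proved the logarithmic bound for all boundary conditions at small $\beta$ by a multiscale expansion, following the Gaussian case in \cite{GS}. Theorem \ref{th:sos} gives the optimal range.

The inequalities of Lemma \ref{lem:gin} are those of Ginibre \cite{Gin} and of Messager, Miracle-Sol\'e and Pfister \cite{MMP}, applied directly to the heights. For lattice Gaussians they appear in \cite{FP,RSD}, and part (iii) follows the argument of \cite{RSD}. See \cite{AHPS,EL} for related results on height functions. Lemma \ref{lem:mono} is a differential inequality in the spirit of \cite{AG}. Height functions with randomly contracted bonds were studied at high temperature in \cite{DEG}.

Our method needs $\gamma$ large, and it does not give roughening for the isotropic model $\gamma=\beta$. Nor do we prove that there is a single transition inside the window $|\beta-\beta_R|\le\eps$.

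\section{Correlation inequalities, polymers, etc.}\label{tools}
In this section we collect the tools, state a general comparison theorem, and show that the Ising interface fits its hypotheses.

\subsection{Gradient weights: basic definitions and notation}
Orient the bonds. Let $\Omega$ be the set of $\eta:\Z^2\to\Z$ that vanish outside $\La$, and let $\nabla\eta\in\Z^\cB$ be the gradient. We write $|t|$ for the $\ell^1$ norm of a vector $t$. For an even summable weight $W:\Z^\cB\to[0,\infty)$, and for $\zeta\in\Z^\cB$, $f\in\R^\La$, set
\[
Z_W(\zeta)=\sum_{\eta\in\Omega}W(\nabla\eta+\zeta),\quad
R_W(\zeta)=\frac{Z_W(\zeta)}{Z_W(0)},\quad
\varphi_W(f)=\sum_{\eta\in\Omega}\frac{W(\nabla\eta)}{Z_W(0)}\cos(f\cdot\eta).
\]
Let $w_b(t)=e^{-b|t|}$. When $W(t)=\prod_ew_b(t_e)$ we replace the subscript $W$ by $b$, so that $Z^\xi_b=Z_b(\nabla\xi)$. For $S\subset\cB$, the subscript $b,S$ refers to the weight
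\[
W_{b,S}(t)=\prod_{e\in S}\one_{\{t_e=0\}}\prod_{e\in\cB\setminus S}w_b(t_e).
\]
We write $\widehat W(\theta)=\sum_tW(t)e^{i\theta\cdot t}$. In particular,
\begin{equation}\label{what}
\widehat w_b(\theta)=\frac{\sinh b}{\cosh b-\cos\theta}\in\big[\tanh(b/2),\coth(b/2)\big].
\end{equation}
Let $G\subset(\R/2\pi\Z)^\cB$ be the annihilator of the subgroup $\nabla\Omega$, with normalized Haar measure $d\theta$. The indicator of $\nabla\Omega$ is $\int_Ge^{i\theta\cdot t}d\theta$, and therefore
\begin{equation}\label{dual}
Z_W(\zeta)=\int_G\widehat W(\theta)\,e^{-i\theta\cdot\zeta}\,d\theta.
\end{equation}
Since $\widehat W_{b,S}\ge0$, this gives $R_{b,S}\le1$. Applying this bound to $S\cup\{e\}$, with $\zeta$ supported on $e$, we find that the probability measure with weights $W_{b,S}(\nabla\eta)$ satisfies
\begin{equation}\label{edge}
\bbP_{b,S}(\nabla_e\eta=k)\le w_b(k)\,\bbP_{b,S}(\nabla_e\eta=0),
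\end{equation}
and hence $\bbP_{b,S}(\nabla_e\eta=0)\ge\tanh(b/2)$.

\subsection{Correlation inequalities}
For $t\in\Z$ one has
\begin{equation}\label{fejer}
|t|=\int_{-\pi}^\pi\frac{1-\cos\theta t}{1-\cos\theta}\,\frac{d\theta}{2\pi},\qquad
\one_{\{t\ne0\}}=\int_{-\pi}^\pi(1-\cos\theta t)\,\frac{d\theta}{2\pi}.
\end{equation}

\begin{lemma}\label{lem:gin}
Let $\ell=(\ell_j):\Z^n\to\Z^k$ be linear and injective. Let $v_j(0)=1$ and $v_j(t)=\lambda_je^{-a_j|t|}$ for $t\ne0$, with $a_j>0$ and $\lambda_j\in[0,1]$. For $s\in\Z^k$ set
\[
Z(s)=\sum_{\eta\in\Z^n}\prod_jv_j(\ell_j(\eta)+s_j),
\]
and let $\langle\cdot\rangle_s$ be the associated expectation when $Z(s)>0$. Then, for $f,g\in\R^n$ and $s,s'\in\Z^k$:
\begin{enumerate}[(i)]
\item $\langle\cos(f\cdot\eta)\cos(g\cdot\eta)\rangle_0\ge\langle\cos(f\cdot\eta)\rangle_0\,\langle\cos(g\cdot\eta)\rangle_0$.
\item $|\langle e^{if\cdot\eta}\rangle_s|\le\langle\cos(f\cdot\eta)\rangle_0$.
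\item $2Z(s)Z(s')\le Z(0)\,[Z(s+s')+Z(s-s')]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By continuity we may take $\lambda_j>0$. By \eqref{fejer}, $-\log v_j(t)=\int(1-\cos\theta t)\,\nu_j(d\theta)$ for a positive measure $\nu_j$ on $[-\pi,\pi]$. Hence $v_j(x)v_j(y)=k_j(y+x,y-x)$, where
\[
k_j(p,q)=\exp\Big(-2\int\big(1-\cos\tfrac{\theta p}2\cos\tfrac{\theta q}2\big)\nu_j(d\theta)\Big).
\]
If the integral is restricted to $|\theta|>r$, this kernel is a constant times the exponential of a positive semidefinite kernel. Letting $r\to0$ shows that $k_j$ is positive semidefinite. So is the product
\[
\cK\big((p,s),(q,s')\big)=\one_{\{p\equiv q\bmod2\}}\prod_jk_j\big(\ell_j(p)+s_j,\ell_j(q)+s'_j\big),
\]
as a kernel on $\Z^n\times\Z^k$. Take two copies $\eta,\eta'$ with shifts $s^1,s^2$, and set $p=\eta'+\eta$, $q=\eta'-\eta$. This is a bijection onto the pairs with $p\equiv q\bmod2$, and the product of the two weights is $\cK((p,s^2+s^1),(q,s^2-s^1))$.

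For $\vartheta\in\R$,
\begin{equation}\label{rankone}
\cos(f\cdot\eta)-\cos(f\cdot\eta'-\vartheta)=2\sin\tfrac{f\cdot p-\vartheta}2\,\sin\tfrac{f\cdot q-\vartheta}2 .
\end{equation}
With $s^1=0$ and $s^2=s$, the sum of \eqref{rankone} against $\cK((p,s),(q,s))$ is nonnegative. Optimizing over $\vartheta$ gives (ii). With $s^1=s^2=0$ and $\vartheta=0$, the product of \eqref{rankone} for $f$ and for $g$ gives (i) in the same way. Finally, set $H(r,r')=\sum_{p,q}\cK((p,r),(q,r'))$. Then $2H(r,r')\le H(r,r)+H(r',r')$. Since $H(r,r)=Z(0)Z(r)$ and $H(s+s',s-s')=Z(s)Z(s')$, this is (iii).
\end{proof}

\subsection{Cluster expansion}
We use the theorem of Koteck\'y and Preiss \cite{KP}. Consider a countable set of objects $P$, with real activities $z_P$ and a symmetric, reflexive incompatibility relation $\nsim$. Suppose that there are functions $a,d\ge0$ with
\begin{equation}\label{KP}
\sum_{P'\nsim P}|z_{P'}|\,e^{a(P')+d(P')}\le a(P)\quad\text{for all }P.
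\end{equation}
Then the partition function of every finite subfamily is positive. Its logarithm is a sum of terms $\Phi(\cC)$ over the clusters $\cC$ of the subfamily, that is, the subsets connected under $\nsim$. The term $\Phi(\cC)$ depends only on the activities and incompatibilities within $\cC$, and
\[
\sum_{\cC\nsim P}|\Phi(\cC)|\,e^{\sum_{P'\in\cC}d(P')}\le a(P).
\]

A \emph{polymer} is a nonempty connected set $X\subset\La_{L+1}$. Let $\Xi(z)=\sum_\cX\prod_{X\in\cX}z_X$, where $\cX$ ranges over families of pairwise disjoint polymers. Taking $a(X)=|X|/4$ and $d=0$ we get the following.

\begin{lemma}\label{lem:pol}
There is a universal $z_0>0$ such that $\Xi(z)>0$ for all real activities with $|z_X|\le z_0^{|X|}$. If two such choices $z,z'$ differ only on polymers that contain a given site, then $\Xi(z')\le2\,\Xi(z)$.
\end{lemma}

\subsection{Polymer perturbations of the SOS model}
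Let $\cB_X$ be the set of bonds of $\cB$ with both endpoints in $X$. Note that $|\cB_X|\le2|X|$, and write $\cB_\cX=\cup_{X\in\cX}\cB_X$. Given functions $\rho_X:\Z^{\cB_X}\to[0,\infty)$, define
\begin{equation}\label{W}
W(t)=\sum_\cX\ \prod_{X\in\cX}\rho_X(t_{\cB_X})\prod_{e\in\cB\setminus\cB_\cX}w_b(t_e),
\qquad
\|\rho_X\|=\sum_t\rho_X(t)\,e^{(b-\delta)|t|}.
\end{equation}

\begin{theorem}\label{th:comp}
There exists $\delta_0>0$ such that the following holds for $\delta\le\delta_0$, $b\ge2\delta$ and all $L$. If every $\rho_X$ is even and $\|\rho_X\|\le\delta^{7|X|}$, then
\begin{align}
\varphi_W&\ge\varphi_{b-\delta}, & R_W&\le R_{b-\delta},\label{hot}\\
\varphi_W&\le\varphi_{b+\delta}, & R_W&\ge R_{b+\delta}.\label{cold}
\end{align}
\end{theorem}

This is proved in Sections \ref{lb}--\ref{ub}. The ratio $\rho_X/\prod_ew_b$ is allowed to be unbounded, and no convexity, FKG property or translation invariance is assumed.

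\subsection{Caps, strips and bubbles}
For the rest of Section \ref{tools}, $\gamma$ is larger than a universal constant and
\begin{equation}\label{param}
\kappa=e^{-\gamma/9},\qquad\delta=\kappa^{1/20},\qquad\beta\ge2\delta,\qquad b=\beta+2\kappa^2 .
\end{equation}
A \emph{cap} is a horizontal plaquette. A \emph{strip} over the bond $xy$ of $\Z^2$ is a finite stack of consecutive vertical plaquettes between the columns $x$ and $y$. Caps and strips are called \emph{pieces}. A piece $o$ with $|o|$ plaquettes is given the weight $\omega(o)=\kappa e^{-\delta|o|/4}$.

\begin{lemma}\label{lem:tree}
For every finite set $P$ of plaquettes,
\[
\sum_\cA\prod_{o\in\cA}\omega(o)\le e^{\delta|P|/8}.
\]
The sum is over the finite, possibly empty, sets $\cA$ of pieces such that every connected component of their union meets $P$.
\end{lemma}

\begin{proof}
At most $C\ell$ pieces of size $\ell$ meet a given plaquette. Thus the sum of $\omega(o)e^{\delta|o|/8}$ over the pieces that meet it is at most $C'\kappa\delta^{-2}\le\delta/8$. We prove the bound for the sum restricted to $|\cA|\le n$, by induction on $n$. Let $\cA_1$ consist of the pieces of $\cA$ that meet $P$. Every component of the remaining pieces meets a piece of $\cA_1$. By induction, the sum is at most $\sum_{\cA_1}\prod_{o\in\cA_1}\omega(o)e^{\delta|o|/8}\le e^{\delta|P|/8}$.
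\end{proof}

The surface of a spin configuration splits into caps and maximal strips. Let $n_x$ be the number of caps in the column $x$, and let $d_e$ be the number of vertical plaquettes over the bond $e$. Each end of a maximal strip over $xy$ lies on a cap of column $x$ or $y$. Therefore
\begin{equation}\label{strips}
\#\{\text{maximal strips over }xy\}\le(n_x+n_y)/2 .
\end{equation}
We say that a plaquette lies \emph{over} $Y\subset\Z^2$ if it is a cap in a column of $Y$, or lies over a bond with both endpoints in $Y$. Let $Q_x$ be the $3\times3$ square centered at $x$. Any plaquette that meets the closed column $(x+[-\frac12,\frac12]^2)\times\R$ lies over $Q_x$.

A bubble $\Sigma$ is the boundary of a finite union of unit cubes, so it has an even number of caps in each column. If it has $K$ caps and $A$ vertical plaquettes, its weight is $z_\Sigma=e^{-\gamma K-\beta A}$. By \eqref{strips} it has at most $3K$ pieces. Hence $z_\Sigma e^{\delta|\Sigma|/4+\gamma K/2}$ is at most the product of $\omega$ over its pieces, and Lemma \ref{lem:tree} gives, for every plaquette $p$,
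\begin{equation}\label{bub}
\sum_{\Sigma:\,\Sigma\cap p\ne\emptyset}z_\Sigma\,e^{\delta|\Sigma|/4+\gamma K(\Sigma)/2}\le e^{\delta/8}-1\le\delta/4 .
\end{equation}
Thus \eqref{KP} holds for the gas of disjoint bubbles in $\Z^3$, with $a=\delta|\Sigma|/4$ and $d=\gamma K/2$. Let $K(\cC)$ be the sum of $K(\Sigma)$ over a cluster $\cC$. Since $p$ belongs to the boundary of a unit cube,
\begin{equation}\label{clus}
\sum_{\cC\text{ meeting }p}|\Phi(\cC)|\,e^{\gamma K(\cC)/2}\le1 .
\end{equation}
Let $Y(\cC)$ be the union of the squares $Q_x$ over the columns $x$ that contain a cap of $\cC$. The cluster lies in the closures of these columns. Hence $Y(\cC)$ is connected, and every plaquette that meets $\cC$ lies over $Y(\cC)$. Moreover $|Y(\cC)|\le9K(\cC)/2$.

From now on $n_x$ and $d_e$ refer to the interface, and $N_Y$ is the number of its plaquettes over $Y$. A spin configuration consists of an interface $\Gamma$ and of disjoint bubbles in $V$ that avoid $\Gamma$. Sum over the bubbles, divide by the partition function of the unconstrained bubble gas in $V$, and let $M\to\infty$. The resulting weight of $\Gamma$ is
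\begin{equation}\label{wGamma}
\exp\Big(-\gamma\sum_{x\in\La}n_x-\beta\sum_{e\in\cB}d_e+\sum_YU_Y\Big).
\end{equation}
Here $Y$ ranges over polymers, and $U_Y$ is the sum of $-\Phi(\cC)$ over the clusters in the cylinder $\La\times\Z$ that meet $\Gamma$ and have $Y(\cC)=Y$. The function $U_Y$ depends only on the columns of $\sigma^\Gamma$ in $Y$. It is invariant under vertical translations, and under the reflection $z\mapsto1-z$ combined with a spin flip. By \eqref{clus},
\begin{equation}\label{U}
|U_Y|\le\kappa^{|Y|}N_Y .
\end{equation}
The limit $M\to\infty$ may be exchanged with the sum over $\Gamma$. Indeed, the ratio of the bubble partition functions is at most $1$. The remaining weight is summable by \eqref{strips} and Lemma \ref{lem:tree}, with $P$ the set of plaquettes of $\Gamma$ over the ring $\La_{L+1}\setminus\La$.

\subsection{The interface as a polymer perturbation}
For a polymer $X$, let $J_X$ be the sum of $|\nabla_e\xi|$ over the bonds of the ring that are contained in $X$.

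\begin{proposition}\label{prop:rep}
For every $\xi$ there are functions $\rho^\xi_X\ge0$ with the following properties. Let $W^\xi$ be the associated weight \eqref{W}.
\begin{enumerate}[(i)]
\item For $\eta\in\Omega$, the sum of \eqref{wGamma} over the interfaces with $h=\eta+\xi$ equals $C_\La e^{-\vartheta(\xi)}\,W^\xi(\nabla\eta+\nabla\xi)$. Here $C_\La$ does not depend on $\eta$ or $\xi$, and $0\le\vartheta(\xi)\le\delta J(\xi)$.
\item The function $\rho^0_X$ is even, and $\rho^\xi_X=\rho^0_X$ whenever $J_X=0$.
\item $\|\rho^\xi_X\|\le e^{\delta J_X}\delta^{7|X|}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first make the potentials nonnegative, by the standard device of borrowing from the area term; see e.g.\ \cite{DKS}. Let $c_x=\sum_{Y\ni x}\kappa^{|Y|}$ and $c_e=\sum_{Y\supset e}\kappa^{|Y|}\le2\kappa^2$. Set $\widetilde U_Y=U_Y+\kappa^{|Y|}N_Y$, with the additional term $(2\kappa^2-c_e)d_e$ if $Y$ is a bond $e\in\cB$. By \eqref{U},
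\[
0\le\widetilde U_Y\le4\kappa^{|Y|}N_Y .
\]
Let $\vartheta(\xi)$ be the sum of $c_e|\nabla_e\xi|$ over the bonds of the ring. Then \eqref{wGamma} equals $C_\La e^{-\vartheta(\xi)}$ times
\begin{equation}\label{mayer}
\prod_{x\in\La}e^{-(\gamma+c_x)(n_x-1)}\ \prod_{e\in\cB}e^{-bd_e}\ \sum_\cY\prod_{Y\in\cY}\big(e^{\widetilde U_Y}-1\big),
\end{equation}
where $\cY$ ranges over all sets of polymers.

\smallskip\noindent\emph{Factorization.}
A column of $\sigma^\Gamma$ is determined by $h(x)$ and by its \emph{shape}, that is, its class modulo vertical translations. The numbers $n_x$ are odd. Let $D=\{x:n_x\ge3\}\subset\La$. By Definition \ref{def:h}, $d_e\ge|\nabla_eh|$, with equality if $e$ does not meet $D$.

Call a piece \emph{irregular} if it is a cap in a column of $D$, or a maximal strip over a bond that meets $D$. The other pieces of the surface are \emph{regular}. We claim that a choice of heights and shapes gives a configuration without bubbles if and only if
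\begin{equation}\label{conn}
\text{every component of the union of the irregular pieces meets a regular piece.}
\end{equation}
Indeed, a component that violates \eqref{conn} is a bubble. Conversely, a bubble has an even number of caps in each column. So it contains no regular cap, and hence no regular strip, and it violates \eqref{conn}.

Given $D$ and $\cY$, consider the sets $Q_x$, $x\in D$, and $Y\in\cY$. Group them into classes by joining any two that intersect. The unions of the classes form a family $\cX$ of disjoint polymers. An irregular piece lies in the closed column of some $x\in D$, so it only meets pieces over $Q_x$. Hence \eqref{conn} splits into one condition for each $X\in\cX$, which involves only the columns of $X$. A bond $e\in\cB\setminus\cB_\cX$ does not meet $D$, so its factor in \eqref{mayer} is $w_b(\nabla_eh)$.

We can now define $\rho^\xi_X(t)$. It is zero unless there is $h:X\to\Z$ with gradient $t$ on $\cB_X$ and gradient $\nabla\xi$ on the ring bonds in $X$. In that case
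\begin{equation}\label{rho}
\rho^\xi_X(t)=\sum_{D,\text{ shapes},\,\cY}\ \prod_{x\in D}e^{-(\gamma+c_x)(n_x-1)}\prod_{e\in\cB_X}e^{-bd_e}\prod_{Y\in\cY}\big(e^{\widetilde U_Y}-1\big),
\end{equation}
where the sum is over the choices that satisfy \eqref{conn} and form a single class with union $X$. By vertical translation invariance, the additive constant in $h$ is irrelevant. This proves (i). The reflection $z\mapsto1-z$ with a spin flip sends $h$ to $-h$, which proves (ii).

\smallskip\noindent\emph{The norm.}
In a term of \eqref{rho}, let $K=\sum_{x\in D}n_x\ge3|D|$ and $A=\sum_{e\in\cB_X}d_e\ge|t|$. Then $N_X\le|X|+K+A+J_X$. We prove more than (iii): we bound the sum over $t$ after multiplying each term by $e^{(b-\delta)A}$.

By convexity, $e^{\widetilde U_Y}-1\le\kappa^{|Y|/2}\big(\exp(4\kappa^{|Y|/2}N_Y)-1\big)$. Also, $\sum_{Y\in\cY}|Y|\ge|X|-9|D|$. So the sum over $\cY$ is at most
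\[
\kappa^{(|X|-9|D|)/2}\exp\Big(\sum_{Y\subset X}4\kappa^{|Y|/2}N_Y\Big)\le\kappa^{|X|/2}\,e^{\gamma|D|/2}\,e^{\delta N_X/2}.
\]
Since $-\gamma(K-|D|)+\gamma|D|/2\le-\gamma K/2$, it remains to estimate
\begin{equation}\label{norm1}
\kappa^{|X|/2}e^{\delta(|X|+J_X)/2}\sum_t\ \sum_{D,\text{ shapes}}e^{-(\gamma-\delta)K/2}\,e^{-\delta A/2}.
\end{equation}
By \eqref{strips} there are at most $8K/3$ irregular strips, and so at most $4K$ irregular pieces. Moreover $e^{-(\gamma-\delta)K/2}\le\kappa^{4K}e^{-\delta K/4}$. Hence the summand is at most $e^{-\delta|t|/4}\prod\omega(o)$, with the product over the irregular pieces.

Given $h$, these pieces determine $D$ and the shapes. The regular pieces belong to the SOS surface of $h$ over $X$, which has $|X|+|t|+J_X$ plaquettes. By \eqref{conn} and Lemma \ref{lem:tree}, the inner sum in \eqref{norm1} is at most $e^{\delta(|X|+J_X)/8}e^{-\delta|t|/8}$. Finally, $\sum_te^{-\delta|t|/8}\le(17/\delta)^{2|X|}$ and $\sqrt\kappa=\delta^{10}$. Thus \eqref{norm1} is at most $e^{\delta J_X}(C\delta^8)^{|X|}\le e^{\delta J_X}\delta^{7|X|}$.
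\end{proof}

\section{Lower bound}\label{lb}
This section proves \eqref{hot}. Let $b'=b-\delta$, and define
\[
r=\frac{\cosh b-\cosh b'}{\sinh b'}\ge\delta,\qquad u(0)=1,\qquad u(m)=\frac r{1+r}\,e^{-b'|m|}\quad(m\ne0).
\]
By \eqref{what}, $\widehat u(\theta)$ is proportional to $(\cosh b-\cos\theta)/(\cosh b'-\cos\theta)$. Therefore
\begin{equation}\label{conv}
w_b*u=\mathrm{const}\cdot w_{b'} .
\end{equation}

\begin{lemma}\label{lem:dec}
Under the assumptions of Theorem \ref{th:comp}, there is a finite positive measure $\nu$ on $[-\pi,\pi]^\cB$ such that
\[
W(t)=\int\nu(da)\sum_{m\in\Z^\cB}\cos(a\cdot m)\prod_{e\in\cB}w_b(t_e-m_e)\,u(m_e).
\]
\end{lemma}

We first derive \eqref{hot} from the lemma. Let $\langle\cdot\rangle_\zeta$ be the expectation on pairs $(\eta,m)\in\Omega\times\Z^\cB$ with weights $\prod_ew_b(\nabla_e\eta-m_e+\zeta_e)u(m_e)$. Lemma \ref{lem:gin} applies to it, with the linear forms $\nabla_e\eta-m_e$ and $m_e$. By \eqref{conv}, its partition function is a constant times $Z_{b'}(\zeta)$, and $\langle\cos(f\cdot\eta)\rangle_0=\varphi_{b'}(f)$. Parts (i) and (ii) of Lemma \ref{lem:gin} give, respectively,
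\begin{align*}
\varphi_W(f)&=\frac{\int\nu(da)\,\langle\cos(f\cdot\eta)\cos(a\cdot m)\rangle_0}{\int\nu(da)\,\langle\cos(a\cdot m)\rangle_0}\ge\varphi_{b'}(f),\\
R_W(\zeta)&=R_{b'}(\zeta)\,\frac{\int\nu(da)\,\langle\cos(a\cdot m)\rangle_\zeta}{\int\nu(da)\,\langle\cos(a\cdot m)\rangle_0}\le R_{b'}(\zeta).
\end{align*}
The denominator is positive because it is a positive multiple of $Z_W(0)$.

\begin{proof}[Proof of Lemma \ref{lem:dec}]
Disjoint polymers have disjoint sets of bonds. Hence the Fourier transform of \eqref{W} is
\begin{equation}\label{What}
\widehat W(\theta)=\Xi(z(\theta))\prod_{e\in\cB}\widehat w_b(\theta_e),\qquad
z_X(\theta)=\frac{\widehat\rho_X(\theta)}{\prod_{e\in\cB_X}\widehat w_b(\theta_e)} .
\end{equation}
Write $z_X(\theta)=\sum_m\alpha_X(m)e^{i\theta\cdot m}$, with $m\in\Z^{\cB_X}$. The coefficients are real and even. The norm in \eqref{W}, extended to signed functions by taking absolute values, is submultiplicative under convolution. By \eqref{what}, the Fourier coefficients of $1/\widehat w_b$ have norm $(\cosh b+e^{b'})/\sinh b\le5/\delta$. Moreover $1/u(m)\le(2/\delta)e^{b'|m|}$. Therefore the real numbers
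\[
\widetilde z_X(a)=\sum_m\frac{\alpha_X(m)}{\prod_{e\in\cB_X}u(m_e)}\,e^{ia\cdot m}
\]
are given by absolutely convergent series, and
\[
|\widetilde z_X(a)|\le(10/\delta^2)^{2|X|}\,\|\rho_X\|\le(100\,\delta^3)^{|X|}.
\]
By Lemma \ref{lem:pol}, $\Xi(\widetilde z(a))>0$ for all $a$.

Let $\alpha(m)$, $m\in\Z^\cB$, be the Fourier coefficients of $\Xi(z(\theta))$. By \eqref{What}, $W(t)=\sum_m\alpha(m)\prod_ew_b(t_e-m_e)$. Since $u(0)=1$, a comparison for each family $\cX$ shows that the Fourier coefficients of $\Xi(\widetilde z(a))$ are $\alpha(m)/\prod_eu(m_e)$. The lemma follows with $\nu(da)=(2\pi)^{-|\cB|}\,\Xi(\widetilde z(a))\,da$.
\end{proof}

\section{Monotonicity under random contraction of bonds}\label{mono}
Forcing the gradient to vanish on a bond amounts to an infinite coupling there. The next lemma shows that doing so on a sparse random set has no more effect than a small uniform increase of $b$. Let $E_q$ be the expectation over a set $S\subset\cB$ that contains each bond independently with probability $q$.

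\begin{lemma}\label{lem:mono}
Let $F(b,S)$ be either $\varphi_{b,S}(f)$ or $-R_{b,S}(\zeta)$. Then $F$ is nondecreasing in $b$ and in $S$. For $q\le1/2$,
\[
E_q[F(b,S)]\le F\big(b+4q\coth(b/2),\emptyset\big).
\]
\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle_\zeta$ be the expectation with weights $W_{b,S}(\nabla\eta+\zeta)$. Fix $e\notin S$. In the first case, let $g_e(\theta)$ be the covariance of $\cos(f\cdot\eta)$ and $\cos(\theta\nabla_e\eta)$ under $\langle\cdot\rangle_0$. In the second case, let
\[
g_e(\theta)=R_{b,S}(\zeta)\Big[\big\langle\cos(\theta\nabla_e\eta)\big\rangle_0-\big\langle\cos(\theta(\nabla_e\eta+\zeta_e))\big\rangle_\zeta\Big],
\]
with $g_e=0$ if $R_{b,S}(\zeta)=0$. By Lemma \ref{lem:gin}, $g_e\ge0$ in both cases. Using \eqref{fejer}, one finds in both cases
\begin{align*}
\partial_bF(b,S)&=\sum_{e\notin S}I_e(S),\qquad I_e(S):=\int_{-\pi}^\pi\frac{g_e(\theta)}{1-\cos\theta}\,\frac{d\theta}{2\pi},\\
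F(b,S\cup\{e\})-F(b,S)&=\frac1{\bbP_{b,S}(\nabla_e\eta=0)}\int_{-\pi}^\pi g_e(\theta)\,\frac{d\theta}{2\pi}.
\end{align*}
This proves the monotonicity. Since $1-\cos\theta\le2$, it follows from \eqref{edge} that the last expression is at most $2\coth(b/2)I_e(S)$. Thus $\Psi(b,q)=E_q[F(b,S)]$ satisfies
\[
\partial_q\Psi\le2\coth(b/2)\sum_{e\in\cB}E_q\big[I_e(S\setminus\{e\})\big]=\frac{2\coth(b/2)}{1-q}\,\partial_b\Psi\le4\coth(b/2)\,\partial_b\Psi .
\]
As $\coth$ is decreasing, $\Psi$ is nondecreasing along the segment from $(b,q)$ to $(b+4q\coth(b/2),0)$.
\end{proof}

\section{Upper bound}\label{ub}
This section proves \eqref{cold}. Let $p=\delta^2/16$. In \eqref{W}, mark all the bonds of $\cB_\cX$, and mark each of the other bonds independently with probability $p$. Record the marked set $S$ and the values $s$ of $t$ on $S$. This gives
\begin{equation}\label{mix}
W(t)=\sum_{S\subset\cB}\ \sum_{s\in\Z^S}T(S,s)\,W_{b,S}(t-s),
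\end{equation}
where $s$ is extended by zero and
\[
T(S,s)=(1-p)^{|\cB\setminus S|}\sum_{\cX:\,\cB_\cX\subset S}\ \prod_{X\in\cX}\rho_X(s_{\cB_X})\prod_{e\in S\setminus\cB_\cX}p\,w_b(s_e).
\]
The coefficients $T(S,s)$ are nonnegative and even in $s$. Define the probability measure
\[
\pi(S)=\frac1{Z_W(0)}\sum_{s\in\Z^S}T(S,s)\,Z_{b,S}(s).
\]
Apply Lemma \ref{lem:gin}(ii) to each term of \eqref{mix}. Since $Z_{b,S}$ is even,
\begin{equation}\label{ub1}
\varphi_W(f)\le\sum_S\pi(S)\,\varphi_{b,S}(f).
\end{equation}
Similarly, pairing $s$ with $-s$ and using Lemma \ref{lem:gin}(iii),
\begin{equation}\label{ub2}
R_W(\zeta)=\sum_{S,s}T(S,s)\,\frac{Z_{b,S}(\zeta+s)+Z_{b,S}(\zeta-s)}{2Z_W(0)}\ge\sum_S\pi(S)\,R_{b,S}(\zeta).
\end{equation}

\begin{lemma}\label{lem:dom}
The measure $\pi$ is stochastically dominated by independent bond percolation with density $2p$.
\end{lemma}

Given the lemma, we apply Lemma \ref{lem:mono} with $q=2p$ to \eqref{ub1} and \eqref{ub2}. Since $\coth(b/2)\le1+2/b\le2/\delta$, we have $4q\coth(b/2)\le\delta$. This gives \eqref{cold} and completes the proof of Theorem \ref{th:comp}.

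The conditional law of $S$ given the heights need not be sparse, so we prove the lemma in the dual variables.

\begin{proof}[Proof of Lemma \ref{lem:dom}]
Apply \eqref{dual} to the term of \eqref{mix} with a given $S$. With $z_X$ as in \eqref{What},
\[
\pi(S)=\frac{p^{|S|}(1-p)^{|\cB\setminus S|}}{Z_W(0)}\int_G\Xi\big(z^S(\theta)\big)\prod_{e\in\cB}\widehat w_b(\theta_e)\,d\theta,
\qquad z^S_X=\frac{z_X}{p^{|\cB_X|}}\,\one_{\{\cB_X\subset S\}} .
\]
These activities are real. By \eqref{what},
\[
|z^S_X(\theta)|\le\Big(\frac{\coth(b/2)}p\Big)^{2|X|}\|\rho_X\|\le(1024\,\delta)^{|X|}.
\]
Adding a bond $e$ to $S$ only changes the activities of polymers that contain both endpoints of $e$. By Lemma \ref{lem:pol}, the integrand is positive, and it grows at most by a factor $2$. Thus $\pi(S\cup\{e\})\le\frac{2p}{1-p}\,\pi(S)$ for $e\notin S$. The conditional probability that $e$ is marked, given all the other marks, is therefore at most $2p$.
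\end{proof}

\section{Proof of the main results}\label{proofs}
We use the parameters \eqref{param}. For $\gamma$ large, $\eps\ge3\delta$. Hence $\beta>\eps$ implies $\beta\ge2\delta$, and
\begin{equation}\label{window}
\beta-\eps\le b-\delta,\qquad b+\delta\le\beta+\eps .
\end{equation}

\subsection{Proof of Theorem \ref{th:main}}
By Proposition \ref{prop:rep}, the law of $h$ under $\mu_L$ is proportional to $W^0(\nabla h)$, and $W^0$ satisfies the assumptions of Theorem \ref{th:comp}. So \eqref{main1} follows from \eqref{window} and the monotonicity of $\varphi_b$ in $b$.

We turn to \eqref{main2}. Let $\zeta\in\Z^\cB$ be the gradient of $\xi$, and let $J=J(\xi)$. Then
\begin{equation}\label{Rxi}
\cR(\xi)=e^{-\vartheta(\xi)}\,Z_{W^\xi}(\zeta)/Z_{W^0}(0).
\end{equation}
Call a polymer \emph{special} if $J_X>0$. Deleting the special polymers from $W^\xi$ or from $W^0$ gives the same weight $W'$, to which Theorem \ref{th:comp} applies.

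In $Z_{W^\xi}(\zeta)$, fix the family $\cX_0$ of special polymers and the values $s$ of $\nabla\eta+\zeta$ on $\cB_{\cX_0}$. Remove the factor $\prod_{X\in\cX_0}\rho^\xi_X(s_{\cB_X})$. Since $w_b(0)=1$, what is left is a part of the sum of nonnegative terms that defines $Z_{W'}(\zeta-s)$. By \eqref{hot},
\[
R_{W'}(\zeta-s)\le R_{b-\delta}(\zeta-s)\le e^{(b-\delta)|s|}R_{b-\delta}(\zeta).
\]
Every special polymer contains one of at most $J$ given bonds. So Proposition \ref{prop:rep}(iii) gives $\sum_{\cX_0}\prod_{X\in\cX_0}\|\rho^\xi_X\|\le e^{2\delta J}$. Using also \eqref{cold}, we get
\[
R_{b+\delta}(\zeta)\,Z_{W'}(0)\le Z_{W'}(\zeta)\le Z_{W^\xi}(\zeta)\le e^{2\delta J}R_{b-\delta}(\zeta)\,Z_{W'}(0).
\]
The same argument for $W^0$, with the same special polymers and with $0$ in place of $\zeta$, gives $Z_{W'}(0)\le Z_{W^0}(0)\le e^{2\delta J}Z_{W'}(0)$. Inserting these bounds in \eqref{Rxi},
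\[
e^{-3\delta J}R_{b+\delta}(\zeta)\le\cR(\xi)\le e^{2\delta J}R_{b-\delta}(\zeta).
\]
Now \eqref{main2} follows from \eqref{window} and the monotonicity of $R_b$ in $b$. \qed

\subsection{Proof of Theorem \ref{th:sos}}
The first statement is Lemma \ref{lem:gin}(ii) with $s=\nabla\xi$. Take $f$ supported at the origin. Expanding the squared moduli at $f=0$ gives $\Var^\xi_\beta(\eta(0))\ge\Var_\beta(\eta(0))$. Fourier inversion gives
\[
\bbP^\xi_\beta(\eta(0)=k)\le\bbP_\beta(\eta(0)=0).
\]
The law of $\eta(0)$ is log-concave \cite[Section 8.2]{She}, and the largest atom of a log-concave law on $\Z$ is at most a universal constant divided by its standard deviation. By \eqref{dich}, for large $L$,
\begin{equation}\label{atom}
\bbP_\beta(\eta(0)=0)\le C/\sqrt{\log L}\qquad\text{if }\beta\le\beta_R .
\end{equation}
By the DLR equations, a Gibbs measure would then give probability zero to each value of $\eta(0)$, which is impossible. For $\beta>\beta_R$ the measures $\bbP_\beta$ converge to a Gibbs measure as $L\to\infty$; see \cite{Lam}. \qed

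\subsection{Proof of Corollary \ref{cor:rough}}
A bubble that encloses the origin has $K\ge2$. It has a cap at height $k+\frac12$ above the origin for some $0\le k\le|\Sigma|$. By \eqref{bub} and the Peierls argument,
\[
\mu^+(\sigma(0,0)=-1)\le\tfrac\delta4\,e^{-\gamma}\sum_{k\ge0}e^{-\delta k/4}\le2e^{-\gamma}.
\]
So $m^*:=\mu^+[\sigma(0,0)]>0$ and $\mu^+\ne\mu^-$.

From \eqref{main1}, for every $f$,
\begin{equation}\label{var}
\Var_{\beta+\eps}(f\cdot\eta)\le\Var_{\mu_L}(f\cdot h)\le\Var_{\beta-\eps}(f\cdot\eta).
\end{equation}
The statements on the variance follow from \eqref{dich} and the known bound $\Var_a(\eta(0))\le C_a\log L$, valid for every $a>0$. We recall its proof. Write $\eta(0)=\psi\cdot\nabla\eta$, with $\psi$ a unit flow such that $\|\psi\|_2^2\le C\log L$. By duality, $\bbE_a[e^{i\lambda\eta(0)}]$ is the average of $\prod_e\widehat w_a(\theta_e+\lambda\psi_e)/\widehat w_a(\theta_e)$ under a symmetric probability measure on $G$. By Jensen's inequality and Taylor's formula, it is at least $\exp(-C_a\lambda^2\|\psi\|_2^2)$. Now let $\lambda\to0$.

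To pass from $h$ to the spins, we show that $\Gamma$ stays close to $h$. Recall the area $A$ of a polymer from the proof of Proposition \ref{prop:rep}. If $x\notin D$, the only cap of column $x$ is at height $h(x)+\frac12$. If $x\in D$, then by \eqref{conn} all its caps are within distance $2A$ of that height, where $A$ refers to the polymer containing $x$. Remove this polymer as in the proof of \eqref{main2}, and use $R_{W^0}\le R_{b-\delta}\le1$. Since the norm was estimated with the factor $e^{(b-\delta)A}$, the probability that $x$ lies in a polymer with $A\ge k$ is at most
\[
e^{-(b-\delta)k}\sum_{X\ni x}\delta^{7|X|}\le e^{-\delta k}.
\]
Moreover, by \eqref{var} and \eqref{edge}, the gradients of $h$ have variances bounded uniformly in $L$. Hence, for each fixed $n$,
\begin{equation}\label{tight}
\text{the maximal distance from $h(0)$ of the heights of $\Gamma$ over $\La_n$ is tight as }L\to\infty .
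\end{equation}

Given $\Gamma$, the spins whose unit cubes meet $\Gamma$ agree with $\sigma^\Gamma$. The other sites split into components, each of which carries an Ising measure with plus or with minus boundary condition, according to the sign of $\sigma^\Gamma$. By the FKG inequality, a plus measure in any region dominates $\mu^+$. If the region contains a large cube, then near the center of the cube the measure is close to $\mu^+$, uniformly in the region. The same holds for the minus sign.

In case (a), \eqref{main1}, Fourier inversion and \eqref{atom} give $\sup_k\mu_L(h(0)=k)\to0$. By \eqref{tight} and symmetry, any fixed cube lies entirely below $\Gamma$, or entirely above it, each with probability tending to $\frac12$. Hence $\mu_L\to\frac12(\mu^++\mu^-)$.

In case (b), $h(0)$ is tight. By \eqref{tight} there is $k$ such that, for all $L$,
\[
\mu_L[\sigma(0,-k)]\ge m^*/2,\qquad\mu_L[\sigma(0,k)]\le-m^*/2 .
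\]
So no limit point of $\mu_L$ is translation invariant. \qed

\end{document}
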